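\documentclass[10pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Assumption}[Theorem]{Assumption}
\newtheorem{Definition}[Theorem]{Definition}
\theoremstyle{remark}
\newtheorem{Remark}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cV}{\mathcal V}
\newcommand{\cI}{\mathcal I}
\newcommand{\cO}{\mathcal O}
\newcommand{\inr}[1]{\langle #1\rangle}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\SDP}{\mathrm{SDP}}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title{Sparse PCA beyond the semidefinite relaxation. Approximation exponent $2/7$ for arbitrary covariance matrices. Applications to $2\to q$ norms and to robustness.}
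\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study sparse PCA with no assumption on the covariance matrix. For every fixed $\eta>0$, we give a deterministic polynomial-time algorithm that takes any positive semidefinite $d\times d$ matrix and any $k$, and returns a $k$-sparse unit vector whose variance is within a factor $d^{2/7+\eta}$ of the optimum. To our knowledge, this is the first improvement on the exponent $1/3$ obtained by Chan, Papailiopoulos and Rubinstein in 2016. The standard semidefinite relaxation cannot certify any exponent below $1/3$. The same method approximates the $2\to q$ norm of a matrix with $n$ columns within $n^{(q-2)/(8q)+\eta}$ for every even $q\geq4$, which is $n^{1/16+\eta}$ for $q=4$. We deduce polynomial-time guarantees under adversarial contamination for sparse PCA with $O(k\log(ed/k))$ observations, and for covariance estimation under a fourth moment assumption alone.
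\end{abstract}

{\bf keywords:} sparse PCA, approximation algorithms, SDP relaxation, hypercontractive norms, heavy tails, adversarial contamination.

\section{Introduction}\label{sec:intro}

Many estimators maximize a linear function $Z\mapsto\inr{A,Z}$ of a data matrix $A$. Lecu\'e and Neirac \cite{LN} analyze them as empirical risk minimizers for a linear loss, with sparse PCA as their main application. Their analysis uses two properties of the spiked covariance model: the semidefinite (SDP) relaxation is exact at the population level, and the excess risk is curved around the oracle. For a general covariance matrix, neither property need hold. The risk still makes sense, since it measures explained variance, and one can ask how close to its optimum an efficient procedure can get. This is the question studied here. It arises in the two problems described below.

\paragraph{Notations.} We write $[m]=\{1,\dots,m\}$. The Euclidean norm of a vector, matrix or tensor is $\norm{\cdot}_2$, its entrywise $\ell_p$ norm is $\norm{\cdot}_p$, and the operator norm is $\norm{\cdot}_{\op}$. The entrywise $r$-th power of $z$ is $z^{\circ r}$. The $L$ factors of a tensor in $(\R^n)^{\otimes L}$ are called its legs. Running times count operations on real numbers, and diagonalizing a symmetric matrix is treated as a polynomial-time operation.

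\paragraph{Sparse PCA.} For a $d\times d$ matrix $A\succeq0$ and $k\in[d]$, let
\begin{equation}\label{eq:spca}
\OPT_k(A)=\max\left\{\inr{A,\beta\beta^\top}:\norm{\beta}_2=1,\ \norm{\beta}_0\leq k\right\}.
\end{equation}
Computing this value is NP-hard \cite{MI}. Chan, Papailiopoulos and Rubinstein \cite{CPR} approximate it within a factor $d^{1/3}$, and they exclude every constant factor under the small-set expansion hypothesis. Their ratio is the worst case of $\min(\sqrt k,d/k)$, attained at $k=d^{2/3}$. Later work has given other algorithms \cite{LX}, faster ones \cite{IP}, and recovery guarantees beyond the spiked identity model \cite{KSTZ}. We know of no improvement of the exponent. Better certificates are known when $A$ is random \cite{DHPT}, but they rely on cancellations that an arbitrary matrix need not have.

\paragraph{Moments of a data set.} For $B\in\R^{m\times n}$, let $\norm{B}_{2\to q}=\max_{\norm v_2=1}\norm{Bv}_q$. When the rows of $B$ are observations, a maximizer is a direction in which the data have the largest $q$-th moment. Robust covariance estimators look for outliers in such directions. Efficient ones usually assume that the moment bound of the distribution has a sum-of-squares proof \cite{KSS}. For arbitrary matrices, constant-factor approximation of $\norm B_{2\to4}$ is impossible in polynomial time under the exponential time hypothesis \cite{BBHKSZ}. A spectral algorithm achieves the ratio $n^{1/4}$, and the best ratio we know of is $n^{1/8}$, due to Hopkins and Tiegel \cite{HT}.

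\paragraph{Goal of the paper.} We improve both exponents with one method. For every fixed $\eta>0$, the following can be done in polynomial time.
\begin{itemize}
\item Sparse PCA can be approximated within $d^{2/7+\eta}$ (Theorem~\ref{theo:spca}, our main result). The standard SDP has an integrality gap of at least $c\,d^{1/3}/\log d$ (Proposition~\ref{prop:gap}).
\item The same ratio, up to a constant, can be achieved from $O(k\log(ed/k))$ sub-Gaussian observations with any covariance matrix, even when a constant fraction of them is corrupted (Corollary~\ref{coro:robust_spca}).
\item The $2\to4$ norm can be approximated within $n^{1/16+\eta}$ (Theorem~\ref{theo:2q}). This gives an estimator of the covariance matrix with error $O(d^{1/8+\eta}\sqrt\epsilon)$ under $\epsilon$-contamination, assuming only bounded fourth moments (Corollary~\ref{coro:cov}).
\end{itemize}
We do not determine the optimal exponents. For sparse PCA, a standard average-case conjecture excludes exponents below $1/4$ (Remark~\ref{rem:barrier}). The running times have degree $O(1/\eta)$, so the algorithms are of theoretical interest.

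\paragraph{Framework.} Both problems maximize a monotone norm of the vector $(\inr{b_i,v}^2)_{i\in[m]}$ over unit vectors $v$. Let $u$ be a maximizer. We do not try to construct a vector correlated with $u$ directly. We construct a tensor of large constant order $L$ that is correlated with $u^{\otimes L}$, by summing over closed walks in the Gram matrix of the $b_i$. Its correlation and its norm are traces of powers of positive semidefinite matrices, so both can be bounded without any cancellation. We then round the tensor to a vector, with no loss per leg.

Several ingredients have precedents. Tensor networks were used to design spectral methods for random models in \cite{MW}, and traces of high powers are used for random matrices in \cite{DHPT}. Our rounding lemma is a constructive form of the classical argument for the multiplicativity of $2\to q$ norms under tensor products \cite{Beckner}. Searching over tuples of constant length is in the spirit of \cite{BCCFV,BKS}. The new point is that the tensor of closed walks can be controlled, for every input, by the values of vectors that the algorithm itself finds.

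\section{General approximation bounds by tensor rounding}\label{sec:general}

This section defines the algorithm and states a bound valid for every monotone norm. All proofs are in Section~\ref{sec:proofs}.

\subsection{General framework}

Let $B\in\R^{m\times n}$ be a nonzero matrix with rows $b_1,\dots,b_m$, and let $A=BB^\top$. Let $\norm\cdot$ be a norm on $\R^m$ that is \emph{monotone}: $\norm z\leq\norm{z'}$ whenever $|z_i|\leq|z_i'|$ for all $i$. Its dual norm $\norm\cdot_*$ is then monotone too. We set
\[
\varphi(v)=\norm{(Bv)^{\circ2}},\qquad \OPT=\max_{\norm v_2=1}\varphi(v),
\]
and we fix a unit vector $u$ with $\varphi(u)=\OPT$.

The norm extends to arrays $z\in\R^{[m]^L}$ by iteration. Let $\norm z_{(1)}=\norm z$ and
\[
\norm z_{(L)}=\Big\|\big(\norm{z_{i,\cdot}}_{(L-1)}\big)_{i\in[m]}\Big\|,
\]
where $z_{i,\cdot}$ is the slice with first index $i$. Define $\norm\cdot_{*,(L)}$ from $\norm\cdot_*$ in the same way. Applying duality one index at a time gives
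\begin{equation}\label{eq:holder}
\inr{w,z}\leq\norm w_{*,(L)}\norm z_{(L)}.
\end{equation}

\subsection{Rounding a tensor}

\begin{Definition}\label{def:list}
Let $Q\in(\R^n)^{\otimes L}$. For $0\leq t<L$ and $p=(i_1,\dots,i_t)\in[m]^t$, let $Q_p$ be the tensor obtained by contracting the first $t$ legs of $Q$ with $b_{i_1},\dots,b_{i_t}$. View $Q_p$ as an $n\times n^{L-t-1}$ matrix whose rows are indexed by its first leg, and choose an orthonormal eigenbasis of $Q_pQ_p^\top$. The \emph{rounding list} $\cV(Q)$ is the union of these bases over all $t$ and $p$.
\end{Definition}

The list contains at most $Lm^{L-1}n$ unit vectors. If none of them has a large value, then $Q$ has a small value for the $L$-fold tensor power of the problem. In that case $Q$ cannot be well correlated with $u^{\otimes L}$.

\begin{Lemma}\label{lem:round}
Assume that $\varphi(v)\leq\alpha$ for all $v\in\cV(Q)$. Then
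\begin{equation}\label{eq:round}
\norm{(B^{\otimes L}Q)^{\circ2}}_{(L)}\leq\alpha^L\norm Q_2^2
\end{equation}
and
\begin{equation}\label{eq:nocorr}
\inr{Q,u^{\otimes L}}^2\leq\Big(\frac\alpha\OPT\Big)^L\norm Q_2^2.
\end{equation}
\end{Lemma}

\subsection{The cycle tensor: definition and general bound}

We now construct a tensor that is well correlated with a tensor power of $u$.

\begin{Definition}\label{def:cycle}
Let $r\geq2$ be even and let $\ell\geq2$ be an integer. The \emph{cycle tensor}, of order $r\ell$, is
\[
Q_{r,\ell}=\sum_{i_1,\dots,i_\ell\in[m]}A_{i_1i_2}A_{i_2i_3}\cdots A_{i_\ell i_1}\; b_{i_1}^{\otimes r}\otimes\cdots\otimes b_{i_\ell}^{\otimes r}.
\]
Its \emph{transfer matrix} is the $n^2\times n^2$ matrix
\[
E_r=\sum_{i,j\in[m]}A_{ij}^r\,(b_i\otimes b_j)(b_i\otimes b_j)^\top\succeq0 .
\]
We write $Y_r\in\R^n\otimes\R^n$ for a unit leading eigenvector of $E_r$. The \emph{complexity parameter} of the problem is
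\[
\Gamma_r=\norm{A^{\circ r}}_{*,(2)}.
\]
\end{Definition}

\begin{Lemma}\label{lem:cycle}
Assume that $\varphi(v)\leq\alpha$ for all $v\in\cV(Y_r)$. Then
\[
\inr{Q_{r,\ell},u^{\otimes r\ell}}\geq\Big(\sum_{i=1}^m\inr{b_i,u}^{r+2}\Big)^\ell
\qquad\text{and}\qquad
\norm{Q_{r,\ell}}_2^2\leq n^2(\alpha^2\Gamma_r)^\ell .
\]
\end{Lemma}

The factor $n^2$ does not depend on the length of the cycle, so its cost per leg vanishes as $\ell$ grows.

Let $\cV_0$ consist of the normalized nonzero rows $b_i/\norm{b_i}_2$ and an orthonormal eigenbasis of $B^\top B$. \emph{The algorithm returns a maximizer of $\varphi$ over the list}
\[
\cV_{r,\ell}=\cV_0\cup\cV(Y_r)\cup\cV(Q_{r,\ell}).
\]
It uses $(2mn)^{O(r\ell)}$ operations and evaluations of $\norm\cdot$.

\begin{Theorem}\label{theo:general}
Let $\alpha=\max\{\varphi(v):v\in\cV_{r,\ell}\}$. Then
\[
\Big(\frac\OPT\alpha\Big)^r\Big(\sum_{i=1}^m\inr{b_i,u}^{r+2}\Big)^2\leq n^{2/\ell}\,\alpha^2\,\Gamma_r .
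\]
\end{Theorem}

To use this result, one needs a lower bound on a moment of $Bu$ and an upper bound on $\Gamma_r$. The first is immediate in our examples. The second is the subject of the next section.

\section{Two examples of computation of the complexity parameter}\label{sec:examples}

In both examples, $\Gamma_r$ is controlled by the values of $\varphi$ on the short list $\cV_0$.

\subsection{The sum of the $k$ largest coordinates}

Let $\norm z$ be the sum of the $k$ largest numbers among $|z_1|,\dots,|z_m|$. Its dual norm is $\norm w_*=\max(\norm w_\infty,\norm w_1/k)$.

\begin{Lemma}\label{lem:topk}
If $\varphi\leq\alpha$ on $\cV_0$ and $\sqrt m\leq k\leq m$, then $\Gamma_2\leq\alpha^2m/k$.
\end{Lemma}

\subsection{The $\ell_{q/2}$ norm}

Let $q\geq4$ be even and let $\norm\cdot=\norm\cdot_{q/2}$. Then $\varphi(v)=\norm{Bv}_q^2$, and the iterated norms are again $\ell_{q/2}$ norms.

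\begin{Lemma}\label{lem:lq}
If $\varphi\leq\alpha$ on $\cV_0$ and $r=q-2$, then $\Gamma_r\leq\alpha^rn^{r/2}$.
\end{Lemma}

\section{Sparse PCA}\label{sec:spca}

\subsection{The SDP relaxation and the exponent $1/3$}

We first recall the result that we improve.

\begin{Theorem}[Chan, Papailiopoulos and Rubinstein \cite{CPR}]
There is a polynomial-time algorithm which, given a $d\times d$ matrix $A\succeq0$ and $k\in[d]$, returns a $k$-sparse unit vector $\hat\beta$ with $\hat\beta^\top A\hat\beta\geq d^{-1/3}\,\OPT_k(A)$.
\end{Theorem}

The standard relaxation of \eqref{eq:spca}, introduced in \cite{AGJL}, is
\[
\SDP_k(A)=\max\{\inr{A,Z}:Z\succeq0,\ \Tr Z=1,\ \norm Z_1\leq k\}.
\]
Its penalized form is the estimator analyzed in \cite{WBS,LN}. Its value does not give a better exponent than $1/3$.

\begin{Proposition}\label{prop:gap}
There is an absolute constant $c>0$ such that, for every $d\geq8$ and $k=\lceil2d^{2/3}\rceil$, some nonzero $d\times d$ matrix $A\succeq0$ satisfies
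\[
\SDP_k(A)\geq c\,\frac{d^{1/3}}{\log d}\,\OPT_k(A).
\]
\end{Proposition}

This is a variant of the lower bounds of \cite{KNV,DKNS}, and we claim no novelty for it. Its short proof is included for comparison with the next result.

\subsection{The main result}

Write $A=BB^\top$ with $B\in\R^{d\times n}$ and $n\leq d$, and let $\norm\cdot$ be the sum of the $k$ largest coordinates. Let $B_S$ be the submatrix of $B$ with rows in $S$. Then
\[
\OPT=\max_{|S|=k}\norm{B_S}_\op^2=\OPT_k(A).
\]
Let $\hat v$ maximize $\varphi$ over $\cV_{2,\ell}$. Define $\hat\beta$ by keeping the $k$ coordinates of $B\hat v$ that are largest in absolute value, and normalizing. If $A=0$, take $\hat\beta=e_1$.

\begin{Theorem}\label{theo:spca}
Let $A\succeq0$ be any $d\times d$ matrix, let $k\in[d]$ and let $\ell\geq2$. The $k$-sparse unit vector $\hat\beta$ is computed deterministically in time $d^{O(\ell)}$ and satisfies
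\[
\hat\beta^\top A\hat\beta\geq\frac{\OPT_k(A)}{\rho_\ell(d,k)},
\]
where
\[
\rho_\ell(d,k)=\min\Big(\sqrt k,\ d^{1/(3\ell)}(dk)^{1/6},\ \frac dk\Big)\leq d^{2/7+1/(3\ell)}.
\]
\end{Theorem}

The middle term is the new one. For $k=d^\kappa$ with $1/2<\kappa<5/7$ and $\ell$ large enough, it is polynomially smaller than the other two. At $k=d^{2/3}$, the hardest case for \cite{CPR}, the ratio falls from $d^{1/3}$ to $d^{5/18+1/(3\ell)}$. Taking $\ell$ of order $\log d$ gives the ratio $O(d^{2/7})$ in quasi-polynomial time. The algorithm also certifies the upper bound $\OPT_k(A)\leq\rho_\ell(d,k)\,\hat\beta^\top A\hat\beta$ on every input.

\begin{Remark}\label{rem:barrier}
Take $N=k=\lfloor\sqrt d\rfloor$ centered Gaussian observations, with empirical covariance matrix $\hat\Sigma$. If their covariance is $I_d$, then $\OPT_k(\hat\Sigma)=O(\log d)$ with high probability. If it is $I_d+\theta\beta\beta^\top$ for a $k$-sparse unit vector $\beta$, then $\OPT_k(\hat\Sigma)\geq\theta/2$ with high probability. An algorithm with ratio $d^{1/4-2\eta}$ would therefore detect a spike of size $\theta=d^{1/4-\eta}$. This is polynomially below $\min(k/\sqrt N,\sqrt{d/N})$, a regime where detection is conjectured to need superpolynomial time; see \cite{DKWB,DKNS} for evidence. Under that conjecture, the optimal exponent lies in $[1/4,2/7]$.
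\end{Remark}

\subsection{Adversarially contaminated data}

We use the contamination model considered in \cite{LN}.

\begin{Assumption}\label{ass:contamination}
The vectors $\tilde X_1,\dots,\tilde X_N$ are independent copies of a centered random vector $\tilde X\in\R^d$ with covariance matrix $\Sigma$. An adversary sees them and replaces those indexed by a set $\cO$ with $|\cO|\leq\epsilon N$, where $\epsilon N$ is a positive integer. We observe the resulting vectors $X_1,\dots,X_N$.
\end{Assumption}

We combine Theorem~\ref{theo:spca} with the filter of algorithmic robust statistics \cite{DK}. Given weights $w\in[0,1]^N$ and scores $t_i\geq0$ with $\sum_iw_it_i>0$, a \emph{filtering step} is the update
\begin{equation}\label{eq:filter}
w_i\leftarrow w_i\Big(1-\frac{t_i}{\max\{t_j:w_j>0\}}\Big).
\end{equation}
Each step sets at least one positive weight to zero, so there are at most $N$ steps.

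Start from $w=(1,\dots,1)$. At round $s$, apply Theorem~\ref{theo:spca} to $A_s=N^{-1}\sum_iw_iX_iX_i^\top$ and call the output $\beta_s$. Stop if $\beta_s^\top A_s\beta_s=0$. Otherwise, filter with the scores $t_i=\inr{X_i,\beta_s}^2$. Finally, let $\hat\beta^{\rm rob}$ be the vector $\beta_s$ with the largest trimmed variance
\[
T(\beta)=\min_{|J|=(1-\epsilon)N}\frac1N\sum_{i\in J}\inr{X_i,\beta}^2 .
\]

\begin{Corollary}\label{coro:robust_spca}
Grant Assumption~\ref{ass:contamination}, and assume that $\norm{\inr{\tilde X,\beta}}_{\psi_2}\leq K(\beta^\top\Sigma\beta)^{1/2}$ for all $k$-sparse $\beta$. There are $c,C>0$, depending only on $K$, such that the following holds. If $\epsilon\leq c$ and $N\geq Ck\log(ed/k)$, then with probability at least $1-2\exp(-cN)$,
\[
(\hat\beta^{\rm rob})^\top\Sigma\,\hat\beta^{\rm rob}\geq\frac{\OPT_k(\Sigma)}{32\,\rho_\ell(d,k)} .
\]
\end{Corollary}

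The bounds of \cite{LN} give a stronger conclusion, namely recovery of the spike, but they concern the spiked model and are informative when $N\theta^2\gtrsim k^2\log(ed/k)$. Here $\Sigma$ is arbitrary: it need not have a spectral gap or a sparse eigenvector.

\section{Hypercontractive norms and heavy-tailed data}\label{sec:2q}

\subsection{Approximation of $2\to q$ norms}

Let $q\geq4$ be even, $r=q-2$, $L=r\ell$ and $\varphi(v)=\norm{Bv}_q^2$. For $q=4$, Theorem~\ref{theo:general} and Lemma~\ref{lem:lq} already give the ratio $n^{1/12+1/(6\ell)}$. A second rounding improves it. Let $y=B^{\otimes L}Q_{r,\ell}$. For $\mathbf i\in[m]^L$, write $b_{\mathbf i}=b_{i_1}\otimes\dots\otimes b_{i_L}$. Let $Q'\in(\R^n)^{\otimes L}$ be a unit leading eigenvector of
\begin{equation}\label{eq:M}
M=\sum_{\mathbf i\in[m]^L}y_{\mathbf i}^r\,b_{\mathbf i}b_{\mathbf i}^\top .
\end{equation}

\begin{Theorem}\label{theo:2q}
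Let $B\in\R^{m\times n}$, let $q\geq4$ be even and let $\ell\geq2$. A maximizer $\hat v$ of $\norm{Bv}_q$ over $\cV_{r,\ell}\cup\cV(Q')$ is computed deterministically in time $(2mn)^{O(q\ell)}$, and
\[
\norm B_{2\to q}\leq n^{\frac{q-2}{8q}+\frac1{2q\ell}}\,\norm{B\hat v}_q .
\]
\end{Theorem}

The ratio does not depend on the number of rows. For $q=4$ it is $n^{1/16+1/(8\ell)}$, which approaches the square root of the ratio in \cite{HT}.

\subsection{Robust covariance estimation with four moments}

Start from $w=(1,\dots,1)$. Apply Theorem~\ref{theo:2q} with $q=4$ to the rows $(w_i/N)^{1/4}X_i$. If the output $\hat v$ satisfies $N^{-1}\sum_iw_i\inr{X_i,\hat v}^4>4$, filter with the scores $t_i=\inr{X_i,\hat v}^4$ and repeat. Otherwise return $\hat\Sigma=N^{-1}\sum_iw_iX_iX_i^\top$.

\begin{Corollary}\label{coro:cov}
Grant Assumption~\ref{ass:contamination}, and assume that $\E\inr{\tilde X,v}^4\leq1$ for all unit vectors $v$. If $N\geq3d^4/(\epsilon\delta)$, then with probability at least $1-\delta$,
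\[
\norm{\hat\Sigma-\Sigma}_\op\leq6\,d^{1/8+1/(4\ell)}\sqrt\epsilon .
\]
\end{Corollary}

No sum-of-squares certificate of the moment bound is assumed, and we have not tried to optimize the sample size. On the same event, for every compact set $\mathcal C\subset\{Z\succeq0:\Tr Z=1\}$, a maximizer of $\inr{\hat\Sigma,Z}$ over $\mathcal C$ has excess risk at most $2\norm{\hat\Sigma-\Sigma}_\op$ for the linear loss $-\inr{\tilde X\tilde X^\top,Z}$.

\section{Proofs}\label{sec:proofs}

All statements are trivial when $B=0$, so we assume $B\neq0$. Then $\max_{\cV_0}\varphi>0$.

\subsection{Proofs of Section~\ref{sec:general}}

\subsubsection{Proof of Lemma~\ref{lem:round}}

View $Q$ as an $n\times n^{L-1}$ matrix. Write $QQ^\top=\sum_j\mu_jv_jv_j^\top$ with $v_j\in\cV(Q)$, $\mu_j\geq0$ and $\sum_j\mu_j=\norm Q_2^2$. The contraction $Q_i$ of the first leg with $b_i$ satisfies
\[
\norm{Q_i}_2^2=b_i^\top QQ^\top b_i=\sum_j\mu_j\inr{b_i,v_j}^2 .
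\]
By the triangle inequality,
\begin{equation}\label{eq:onestep}
\Big\|\big(\norm{Q_i}_2^2\big)_{i\in[m]}\Big\|\leq\sum_j\mu_j\varphi(v_j)\leq\alpha\norm Q_2^2 .
\end{equation}
For $L=1$, this is \eqref{eq:round}. Let $L>1$. The slice of $B^{\otimes L}Q$ with first index $i$ is $B^{\otimes(L-1)}Q_i$, and $\cV(Q)$ contains a rounding list of $Q_i$. By induction,
\[
\norm{(B^{\otimes(L-1)}Q_i)^{\circ2}}_{(L-1)}\leq\alpha^{L-1}\norm{Q_i}_2^2\qquad\text{for all }i\in[m].
\]
Monotonicity of the norm and \eqref{eq:onestep} give \eqref{eq:round}.

For \eqref{eq:nocorr}, choose $w$ with $\norm w_*=1$ and $\inr{w,(Bu)^{\circ2}}=\OPT$. Replacing its entries by their absolute values, we may assume $w\geq0$. The matrix $H=\sum_iw_ib_ib_i^\top$ is positive semidefinite. For every unit vector $v$ we have $v^\top Hv\leq\varphi(v)\leq\OPT$, with equality at $u$. Hence $Hu=\OPT\cdot u$. So $u^{\otimes L}$ is a unit eigenvector of $H^{\otimes L}\succeq0$ with eigenvalue $\OPT^L$, and
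\[
\OPT^L\inr{Q,u^{\otimes L}}^2\leq\inr{Q,H^{\otimes L}Q}=\inr{w^{\otimes L},(B^{\otimes L}Q)^{\circ2}} .
\]
Since $\norm{w^{\otimes L}}_{*,(L)}=1$, inequalities \eqref{eq:holder} and \eqref{eq:round} bound the right-hand side by $\alpha^L\norm Q_2^2$. \qed

\subsubsection{Proof of Lemma~\ref{lem:cycle}}

For any finite families of vectors $(f_a)$ and real numbers $(c_a)$, expanding the product gives
\begin{equation}\label{eq:trace}
\Tr\Big[\Big(\sum_ac_af_af_a^\top\Big)^\ell\Big]=\sum_{a_1,\dots,a_\ell}\ \prod_{t=1}^\ell c_{a_t}\inr{f_{a_t},f_{a_{t+1}}},\qquad a_{\ell+1}=a_1 .
\end{equation}

Let $x=Bu$ and $W=\sum_ix_i^rb_ib_i^\top$. Since $r$ is even, $W\succeq0$. By \eqref{eq:trace},
\[
\inr{Q_{r,\ell},u^{\otimes r\ell}}=\sum_{i_1,\dots,i_\ell}\prod_{t=1}^\ell x_{i_t}^rA_{i_ti_{t+1}}=\Tr(W^\ell)\geq(u^\top Wu)^\ell=\Big(\sum_ix_i^{r+2}\Big)^\ell .
\]

For the norm, apply \eqref{eq:trace} with $a=(i,j)$, $f_a=b_i\otimes b_j$ and $c_a=A_{ij}^r$:
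\[
\norm{Q_{r,\ell}}_2^2=\sum_{i_1,\dots,i_\ell}\sum_{j_1,\dots,j_\ell}\prod_{t=1}^\ell A_{i_tj_t}^rA_{i_ti_{t+1}}A_{j_tj_{t+1}}=\Tr(E_r^\ell)\leq n^2\norm{E_r}_\op^\ell .
\]
Finally, use \eqref{eq:holder}, and then \eqref{eq:round} for the tensor $Y_r$ of order two:
\[
\norm{E_r}_\op=\inr{Y_r,E_rY_r}=\inr{A^{\circ r},(B^{\otimes2}Y_r)^{\circ2}}\leq\Gamma_r\,\alpha^2 .
\]
This proves the second bound. \qed

\subsubsection{Proof of Theorem~\ref{theo:general}}

Combine Lemma~\ref{lem:cycle} with \eqref{eq:nocorr}, for $Q=Q_{r,\ell}$ and $L=r\ell$:
\[
\Big(\sum_i\inr{b_i,u}^{r+2}\Big)^{2\ell}\leq\inr{Q_{r,\ell},u^{\otimes r\ell}}^2\leq\Big(\frac\alpha\OPT\Big)^{r\ell}n^2(\alpha^2\Gamma_r)^\ell .
\]
The result follows by taking $\ell$-th roots. \qed

\subsection{Proofs of Section~\ref{sec:examples}}

The $i$-th row of $A$ is $Bb_i$, and $\cV_0$ contains the normalized nonzero rows of $B$. So $\varphi\leq\alpha$ on $\cV_0$ implies
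\begin{equation}\label{eq:rows}
\big\|(A_{ij}^2)_{j\in[m]}\big\|=\varphi(b_i)\leq\alpha\norm{b_i}_2^2\qquad\text{for all }i\in[m].
\end{equation}

\subsubsection{Proof of Lemma~\ref{lem:topk}}

The left-hand side of \eqref{eq:rows} is at least $A_{ii}^2=\norm{b_i}_2^4$. Hence $\norm{b_i}_2^2\leq\alpha$, and
\begin{equation}\label{eq:rowsk}
\sum_{j\in S}A_{ij}^2\leq\alpha^2\qquad\text{for all $i\in[m]$ and all $S\subset[m]$ with }|S|=k .
\end{equation}
In particular, $\max_jA_{ij}^2\leq\alpha^2$. Averaging \eqref{eq:rowsk} over $S$ gives $\sum_jA_{ij}^2\leq\alpha^2m/k$. Since $m\leq k^2$, every row of $A^{\circ2}$ has dual norm at most $\max(\alpha^2,\alpha^2m/k^2)=\alpha^2$. Therefore
\[
\Gamma_2\leq\alpha^2\norm{(1,\dots,1)}_*=\alpha^2m/k ,
\]
as claimed. \qed

\subsubsection{Proof of Lemma~\ref{lem:lq}}

The dual norm is $\norm\cdot_{q/r}$, so $\Gamma_r=(\sum_{i,j}A_{ij}^q)^{r/q}$. By \eqref{eq:rows}, $\sum_jA_{ij}^q\leq\alpha^{q/2}\norm{b_i}_2^q$. The list $\cV_0$ contains an orthonormal basis $v_1,\dots,v_n$ of $\R^n$, so
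\[
\Big(\sum_i\norm{b_i}_2^q\Big)^{2/q}=\Big\|\sum_{j=1}^n(Bv_j)^{\circ2}\Big\|_{q/2}\leq n\alpha .
\]
Thus $\sum_{i,j}A_{ij}^q\leq\alpha^qn^{q/2}$, which gives the claim. \qed

\subsection{Proofs of Section~\ref{sec:spca}}

\subsubsection{Proof of Proposition~\ref{prop:gap}}

Let $G$ be a $d\times k$ matrix of independent random signs, and let $A=GG^\top/k$. Then $\E\norm A_2^2=d+d(d-1)/k\leq2d^2/k$. By Markov's inequality, $\norm A_2^2\leq8d^2/k\leq k^2$ with probability at least $3/4$.

A $k\times k$ matrix of independent signs has operator norm at most $C(\sqrt k+t)$ with probability at least $1-2e^{-t^2}$ \cite[Theorem~4.4.5]{V}. Take $t^2=k\log d+3$ and a union bound over the at most $d^k$ sets of $k$ rows. We get $\OPT_k(A)\leq C'\log d$ with probability at least $3/4$.

Fix an outcome with both properties and let $Z=A/d$. Then $Z\succeq0$, $\Tr Z=1$ and $\norm Z_1\leq\norm A_2\leq k$. Since $A$ has rank at most $k$,
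\[
\SDP_k(A)\geq\frac{\norm A_2^2}d\geq\frac{(\Tr A)^2}{kd}=\frac dk\geq\frac{d^{1/3}}3 .
\]
Dividing by $\OPT_k(A)$ gives the result. \qed

\subsubsection{Proof of Theorem~\ref{theo:spca}}

Here $m=d$ and $n\leq d$, so the running time is $d^{O(\ell)}$. Let $\alpha=\varphi(\hat v)$ and $\lambda=\OPT_k(A)$. By the definition of $\hat\beta$,
\[
\hat\beta^\top A\hat\beta=\norm{B^\top\hat\beta}_2^2\geq\inr{\hat\beta,B\hat v}^2=\alpha .
\]
It remains to bound $\lambda/\alpha$ by each of the three terms. The first two arguments below are those of \cite{CPR}.

The list $\cV_0$ contains a leading eigenvector $v$ of $B^\top B$. Hence
\[
\alpha\geq\varphi(v)\geq\frac kd\norm{Bv}_2^2=\frac kd\norm A_\op\geq\frac kd\lambda ,
\]
that is, $\lambda/\alpha\leq d/k$.

Let $S$ be an optimal support of size $k$. The operator norm of a matrix is at most its Euclidean norm, so \eqref{eq:rowsk}, whose proof holds for every $k$, gives $\lambda^2\leq\sum_{i,j\in S}A_{ij}^2\leq k\alpha^2$. Thus $\lambda/\alpha\leq\sqrt k$.

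We turn to the middle term. If $k\leq\sqrt d$, then $\sqrt k\leq(dk)^{1/6}$ and there is nothing to prove. Let $k\geq\sqrt d$. The $k$ largest numbers $\inr{b_i,u}^2$ sum to $\lambda$, so $\sum_i\inr{b_i,u}^4\geq\lambda^2/k$ by the Cauchy--Schwarz inequality. Theorem~\ref{theo:general} with $r=2$ and Lemma~\ref{lem:topk} yield
\[
\Big(\frac\lambda\alpha\Big)^2\,\frac{\lambda^4}{k^2}\leq d^{2/\ell}\,\alpha^4\,\frac dk .
\]
This is $(\lambda/\alpha)^6\leq d^{2/\ell}\,dk$, as required.

Finally, a minimum is at most any weighted geometric mean, so
\[
\min\Big((dk)^{1/6},\frac dk\Big)\leq\big((dk)^{1/6}\big)^{6/7}\Big(\frac dk\Big)^{1/7}=d^{2/7}.
\]
Hence $\rho_\ell(d,k)\leq d^{2/7+1/(3\ell)}$. \qed

\subsubsection{Proof of Corollary~\ref{coro:robust_spca}}

We work on the event of Lemma~\ref{lem:stable}. Write $\cI=[N]\setminus\cO$ and $\rho=\rho_\ell(d,k)$. Let $s$ be the first round at which
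\begin{equation}\label{eq:goodround}
\beta_s^\top A_s\beta_s\leq4\,\beta_s^\top\Sigma\beta_s .
\end{equation}
It exists because the left-hand side vanishes at the last round.

At each earlier round, the upper bound in \eqref{eq:stable} shows that $\cI$ contributes less than half of $\sum_iw_it_i$. By Lemma~\ref{lem:filter}, the weights at round $s$ satisfy $\sum_{i\in\cI}(1-w_i)\leq\epsilon N$. So \eqref{eq:stable} applies to the weights $w_i\mathbf 1_{i\in\cI}$, and $\OPT_k(A_s)\geq\OPT_k(\Sigma)/2$. Theorem~\ref{theo:spca} and \eqref{eq:goodround} now give
\[
\beta_s^\top\Sigma\beta_s\geq\frac{\OPT_k(\Sigma)}{8\rho}.
\]

Among the sets $J$ of size $(1-\epsilon)N$, one is contained in $\cI$, and each contains at least $(1-2\epsilon)N$ elements of $\cI$. By \eqref{eq:stable}, it follows that $\beta^\top\Sigma\beta/2\leq T(\beta)\leq2\beta^\top\Sigma\beta$ for every $k$-sparse $\beta$. Selecting the largest value of $T$ therefore loses at most a factor $4$. \qed

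\subsection{Proofs of Section~\ref{sec:2q}}

\subsubsection{Proof of Theorem~\ref{theo:2q}}

Let $\alpha=\norm{B\hat v}_q^2$ and $\lambda=\OPT=\norm B_{2\to q}^2$, and write $Q=Q_{r,\ell}$. We first prove a stronger form of \eqref{eq:nocorr}.

The vector $u$ maximizes $\sum_i\inr{b_i,v}^q$ on the sphere, so $\sum_i\inr{b_i,u}^{q-1}b_i=\lambda^{q/2}u$. Put $x=(Bu)^{\otimes L}$ and recall that $y=B^{\otimes L}Q$. Taking tensor powers gives
\[
\sum_{\mathbf i}x_{\mathbf i}^q=\lambda^{qL/2},\qquad \sum_{\mathbf i}x_{\mathbf i}^{q-1}y_{\mathbf i}=\lambda^{qL/2}\inr{Q,u^{\otimes L}} .
\]
So $\inr{Q,u^{\otimes L}}$ is the mean of $y_{\mathbf i}/x_{\mathbf i}$ under the probability weights $x_{\mathbf i}^q/\lambda^{qL/2}$ on $\{\mathbf i:x_{\mathbf i}\neq0\}$. Since $r=q-2$ is even, Jensen's inequality and \eqref{eq:M} give
\[
\lambda^{qL/2}\inr{Q,u^{\otimes L}}^r\leq\sum_{\mathbf i}y_{\mathbf i}^rx_{\mathbf i}^2=\inr{u^{\otimes L},Mu^{\otimes L}}\leq\norm M_\op .
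\]
Let $y'=B^{\otimes L}Q'$. By \eqref{eq:round}, $\norm y_q^2\leq\alpha^L\norm Q_2^2$ and $\norm{y'}_q^2\leq\alpha^L$. By H\"older's inequality,
\[
\norm M_\op=\sum_{\mathbf i}y_{\mathbf i}^r(y'_{\mathbf i})^2\leq\norm y_q^r\norm{y'}_q^2\leq\alpha^{qL/2}\norm Q_2^r .
\]
Combine the last two displays and raise them to the power $2/r$. As $L=r\ell$, we get
\begin{equation}\label{eq:strong}
\inr{Q,u^{\otimes L}}^2\leq(\alpha/\lambda)^{q\ell}\norm Q_2^2 .
\end{equation}

On the other hand, Lemmas~\ref{lem:cycle} and~\ref{lem:lq} give
\[
\inr{Q,u^{\otimes L}}^2\geq\lambda^{q\ell},\qquad \norm Q_2^2\leq n^2\big(\alpha^qn^{r/2}\big)^\ell .
\]
Inserting these bounds in \eqref{eq:strong} yields $(\lambda/\alpha)^{2q\ell}\leq n^{2+r\ell/2}$. Hence $(\lambda/\alpha)^{1/2}\leq n^{r/(8q)+1/(2q\ell)}$. All the tensors involved have order at most $L\leq q\ell$, which gives the running time. \qed

\subsubsection{Proof of Corollary~\ref{coro:cov}}

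The moment assumption implies $\E\norm{\tilde X}_2^4\leq d^2$. Let
\[
X_i'=\tilde X_i\,\mathbf 1\{\norm{\tilde X_i}_2^4\leq d^2/\epsilon\},\qquad \Sigma'=\frac1N\sum_iX_i'X_i'^\top .
\]
Each point is truncated with probability at most $\epsilon$, and $\E\norm{X_i'}_2^8\leq d^4/\epsilon$. Consider the following three events:
\begin{enumerate}
\item[(a)] at most $2\epsilon N$ points are truncated;
\item[(b)] $\norm{N^{-1}\sum_iX_i'^{\otimes4}-\E X_1'^{\otimes4}}_2\leq1$;
\item[(c)] $\norm{\Sigma'-\E\Sigma'}_2\leq\sqrt\epsilon$.
\end{enumerate}
By Chebyshev's inequality, they fail with probabilities at most $1/(\epsilon N)$, $d^4/(\epsilon N)$ and $d^2/(\epsilon N)$. So all three hold with probability at least $1-\delta$, and we assume that they do.

Let $\cI$ be the set of indices that are neither corrupted nor truncated. By (a), $|\cI^c|\leq3\epsilon N$. By (b), $N^{-1}\sum_i\inr{X_i',v}^4\leq2$ for every unit vector $v$. Hence $\cI$ contributes less than half of $\sum_iw_it_i$ at each filtering step. By Lemma~\ref{lem:filter}, the final weights satisfy $\sum_{i\in\cI}(1-w_i)\leq3\epsilon N$. By Theorem~\ref{theo:2q} and the stopping rule, they also satisfy
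\[
\sup_{\norm v_2=1}\frac1N\sum_iw_i\inr{X_i,v}^4\leq4R,\qquad R=d^{1/4+1/(2\ell)} .
\]

Put $c_i=1-w_i\mathbf 1_{i\in\cI}\in[0,1]$, so that $\sum_ic_i\leq6\epsilon N$. For a unit vector $v$,
\[
v^\top(\hat\Sigma-\Sigma')v=\frac1N\sum_{i\notin\cI}w_i\inr{X_i,v}^2-\frac1N\sum_{i=1}^Nc_i\inr{X_i',v}^2 .
\]
Both sums are nonnegative. By the Cauchy--Schwarz inequality, the first term is at most $\sqrt{3\epsilon\cdot4R}$ and the second is at most $\sqrt{6\epsilon\cdot2}$. Thus $\norm{\hat\Sigma-\Sigma'}_\op\leq\sqrt{12R\epsilon}$. The same inequality gives $0\leq v^\top(\Sigma-\E\Sigma')v\leq\sqrt\epsilon$. Together with (c), the total error is at most $(\sqrt{12R}+2)\sqrt\epsilon\leq6\sqrt{R\epsilon}$. \qed

\section{Appendix}

The two facts below are standard.

\subsection{A property of the filter}

\begin{Lemma}\label{lem:filter}
Let $\cI\subset[N]$. Suppose that $w$ is obtained from $(1,\dots,1)$ by steps \eqref{eq:filter}, and that $\sum_{i\in\cI}w_it_i\leq\frac12\sum_iw_it_i$ at each of them. Then $\sum_{i\in\cI}(1-w_i)\leq N-|\cI|$.
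\end{Lemma}

\begin{proof}
At each step, the weight removed from $i$ is proportional to $w_it_i$. So $\cI$ loses no more weight than its complement, which can lose at most $N-|\cI|$ in total.
\end{proof}

\subsection{Stability of a sub-Gaussian sample}

\begin{Lemma}\label{lem:stable}
Under the assumptions of Corollary~\ref{coro:robust_spca}, the following holds with probability at least $1-2\exp(-cN)$. For every $k$-sparse $\beta$ and every $w\in[0,1]^N$ with $\sum_i(1-w_i)\leq2\epsilon N$,
\begin{equation}\label{eq:stable}
\frac12\,\beta^\top\Sigma\beta\leq\frac1N\sum_{i=1}^Nw_i\inr{\tilde X_i,\beta}^2\leq2\,\beta^\top\Sigma\beta .
\end{equation}
\end{Lemma}

\begin{proof}
Since $2\epsilon N$ is an integer, the extreme points of the set of admissible weights are the indicators of the sets $J$ with $|J|\geq(1-2\epsilon)N$. It suffices to treat these. We may assume $\epsilon\leq1/6$, so that $|J|\geq2N/3$.

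We use \cite[Theorem~4.6.1]{V}. For $M$ independent centered isotropic $K$-sub-Gaussian vectors in dimension at most $k$, it states that, with probability at least $1-2e^{-t^2}$, their empirical second moment matrix is within $K^2\max(\gamma,\gamma^2)$ of the identity in operator norm, where $\gamma=C_0(\sqrt k+t)/\sqrt M$.

Fix $J$ and a support $S$ of size $k$. Apply this result to the restrictions of $(\tilde X_i)_{i\in J}$ to $S$, whitened on the range of their covariance matrix. For $C$ large enough, there is $c_1=c_1(K)>0$ such that, with probability at least $1-2e^{-2c_1N}$,
\[
\frac34\,\beta^\top\Sigma\beta\leq\frac1{|J|}\sum_{i\in J}\inr{\tilde X_i,\beta}^2\leq\frac54\,\beta^\top\Sigma\beta\qquad\text{for all $\beta$ supported on $S$.}
\]
There are at most $(ed/k)^k(e/(2\epsilon))^{2\epsilon N}$ pairs $(S,J)$. This is at most $e^{c_1N}$ when $C$ is large and $c\leq c_1$ is small. A union bound and the inequalities $2/3\leq|J|/N\leq1$ give \eqref{eq:stable}.
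\end{proof}

\end{document}
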